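\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\g{\gamma}
\def\G{\Gamma}
\def\Acal{{\mathcal A}}
\def\Pcal{{\mathcal P}}
\def\Rcal{{\mathcal R}}
\def\Cfrak{{\mathfrak C}}
\def\Dfrak{{\mathfrak D}}
\def\Efrak{{\mathfrak E}}
\def\Sfrak{{\mathfrak S}}
\def\Tfrak{{\mathfrak T}}
\def\Ufrak{{\mathfrak U}}
\def\Wfrak{{\mathfrak W}}
\def\Yfrak{{\mathfrak Y}}
\def\perf{{\rm perf}}
\def\IH{\mathit{IH}}
\def\la{\langle}
\def\ra{\rangle}
\def\pt{{\scriptscriptstyle\bullet}}
\newcommand\ssm{\smallsetminus}
\newcommand\wt{\widetilde}
\newcommand\aut{\operatorname{Aut}}
\newcommand\hocolim{\operatorname{hocolim}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
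\newcommand\KSp{\operatorname{KSp}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\heis{\operatorname{Heis}}
\newcommand\gr{\operatorname{Gr}}
\newcommand\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The stable perfect cone compactification]{The stable homotopy type of the perfect cone compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stacky homotopy type of the limit for $g\to\infty$ of the perfect cone compactifications of $\Acal_g$: it is the product of Quillen's plus construction $B\!\Sp(\ZZ)^+$ and a $K(\QQ,2)$. So its homotopy groups in degree $\ge 3$ are the symplectic $K$-groups of the integers, and its rational cohomology is freely generated by the odd Chern classes of the Hodge bundle and the boundary divisor. We also settle the stabilization problem for these compactifications. Their intersection cohomology and the pure part of their cohomology stabilize. The cohomology itself does not: in every odd degree $\ge 3$ the Betti numbers grow faster than exponentially with $g$.
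\end{abstract}

\maketitle

\section*{Introduction}
Borel \cite{borel} showed that the rational cohomology of the moduli space $\Acal_g$ of principally polarized abelian varieties stabilizes as $g\to\infty$, with limit the polynomial algebra on the odd Chern classes $\lambda_1,\lambda_3,\dots$ of the Hodge bundle. Charney and Lee \cite{charneylee} obtained a similar theorem for the Baily-Borel compactification by replacing that space by a small category (see also \cite{cl:stable}). It has been an open problem whether this has a counterpart for a toroidal compactification \cite[\S 6]{grushevsky}, \cite{ght}, \cite{ht}. The natural candidate is the perfect cone compactification $\Acal_g^\perf$, whose boundary is an irreducible $\QQ$-Cartier divisor $D$ \cite{sb}. Multiplication with a fixed elliptic curve $E$ defines stabilization maps $i_E:\Acal_g^\perf\to\Acal_{g+1}^\perf$.

The strongest results so far are due to Grushevsky, Hulek and Tommasi \cite{ght}, \cite{ght2}. They proved that the homology of $\Acal_g^\perf$ stabilizes near the \emph{top} degree, and that the cohomology of certain rationally smooth open subsets, such as the matroidal locus, stabilizes in low degree. (They also report on a topological approach to the latter by Giansiracusa and Sankaran.) As $\Acal_g^\perf$ is singular, this leaves its cohomology in a fixed degree undetermined. More recently, Canning, Petersen and Ta\"\i bi \cite{cpt} restricted the Galois representations that can occur in the pure part of that cohomology in degree $\le 23$. On the homotopical side, Chen and Looijenga \cite{cl} attached to every toroidal compactification a stacky homotopy type, represented it by a small category, and made this category and its stabilization explicit for $\Acal_g^\perf$.

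Our main result (Theorem \ref{thm:main}) identifies the limit of these stacky homotopy types:
\[
\Acal_\infty^\perf\simeq B\!\Sp(\ZZ)^+\times K(\QQ,2).
\]
So apart from a factor which accounts for $D$, adding the boundary to $\Acal_\infty$ performs Quillen's plus construction. It follows that $\pi_k(\Acal^\perf_\infty)$ is the symplectic $K$-group $\KSp_k(\ZZ)$ for $k\ge 3$, that the boundary is invisible to stable homology with finite coefficients, and that
\[
\textstyle\varprojlim_g H^\pt(\Acal_g^\perf;\QQ)=\QQ[D,\lambda_1,\lambda_3,\lambda_5,\dots].
\]
No trace is left of the classification of perfect forms. This is in contrast with the situation near the top degree, where every cone contributes.

We then describe what happens for finite $g$. For $g$ large compared with $k$, the pure quotient $\gr^W_kH^k(\Acal_g^\perf;\QQ)$ is the degree $k$ part of the above polynomial algebra (Theorem \ref{thm:pure}). The intersection cohomology in degree $k$ stabilizes for $g\ge k+2$ (Theorem \ref{thm:ih}), but for even $k\ge 14$ it is strictly larger than the homology in codegree $k$; this answers both parts of Question 1.3 of \cite{ght}. The full cohomology does not stabilize: for every odd $k\ge 3$ the $k$th Betti number of $\Acal_g^\perf$ is at least $g^{(1/8-o(1))g^2}$ (Theorem \ref{thm:betti}). So the passage to the limit in the main theorem is essential. We do not decide whether the Betti numbers in even degree $\ge 4$ are unbounded as well.

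The main new ingredient is a universality property of minimal vectors (Proposition \ref{prop:force}): every rational linear equation satisfied by a quadratic form of minimum $\ge 1$ becomes, in a suitable larger lattice, a consequence of the fact that certain vectors are minimal. Its proof glues lattices in the classical manner, and it breaks an equation into elementary ones much as in von Staudt's constructions and Mn\"ev's universality theorem. We use it to show that a cone-like torus embedding attached to a cusp has a stably contractible link. What then remains is a question about the homology of parabolic subgroups, which is answered by a vanishing theorem of Betley.
\\

\emph{Notational conventions.} A \emph{lattice} is a free abelian group of finite rank. If $q$ is a quadratic form, then $q(u,v)$ is the symmetric bilinear form with $q(v,v)=q(v)$. We regard groups and partially ordered sets as categories, and we ascribe to a small category $\Cfrak$ the topological attributes of its classifying space $|B\Cfrak|$. Homology has integer coefficients in the first three sections, unless stated otherwise. In the last two sections all coefficients are rational.

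\section{Link systems and their categories}
The categories that appear in \cite{cl} are all made in the same way. It is convenient to have a name for the input.

\begin{definition}
A \emph{link system} consists of a group $\G$ acting on a partially ordered set $\Pcal$ and, for every $x\in\Pcal$, a \emph{link group} $\G^\ell_x$ contained in the stabilizer of $x$, such that $\G^\ell_{\g x}=\g\G^\ell_x\g^{-1}$ and such that $x\le y$ implies $\G^\ell_x\subset\G^\ell_y$. Its \emph{category} has object set $\Pcal$, and a morphism $x\to y$ is a coset $[\g]=\G^\ell_y\g$ with $\g x\le y$. Composition is induced by the product in $\G$.

A \emph{morphism} of link systems is a group homomorphism together with an equivariant order preserving map, both denoted $f$, such that the link group of $x$ is mapped into that of $f(x)$. It induces a functor.
\end{definition}

For a functor $f:\Cfrak\to\Cfrak'$ and an object $y$ of $\Cfrak'$, we write $\Cfrak/y$ for the category of pairs $(x,f(x)\to y)$.

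\begin{lemma}\label{lemma:link}
Let $\Cfrak$ be the category of a link system $(\G,\Pcal)$.
\begin{enumerate}
\item[(i)] If $\Pcal$ has a greatest element $z$, then the inclusion of $\aut(z)=\G/\G^\ell_z$ in $\Cfrak$ is a homotopy equivalence.
\item[(ii)] If $\Pcal$ has a least element $o$ and $\G^\ell_o$ is trivial, then $\Cfrak$ is connected, and $\G=\aut(o)\to\pi_1(\Cfrak,o)$ is onto and trivial on every link group. If all link groups are trivial, then $\G\subset\Cfrak$ is a homotopy equivalence.
\item[(iii)] Let $f:(\G,\Pcal)\to(\G',\Pcal')$ be a morphism with $\G\to\G'$ onto and let $y\in\Pcal'$. Then $\Cfrak/y$ is equivalent to its full subcategory on the objects $(x,[1])$. This is the category of the link system given by the group $f^{-1}(\G'^\ell_y)$ acting on $\{x: f(x)\le y\}$, with the link groups $\G^\ell_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i) the morphisms $[1]:x\to z$ define a natural transformation from the identity to a retraction onto $\aut(z)$.

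In case (ii) the morphisms $\iota_x=[1]:o\to x$ with $x\ne o$ make up a maximal tree, and every morphism $[\g]:x\to y$ satisfies $[\g]\iota_x=\iota_y\g$. So $\G$ generates the fundamental group. If $\g\in\G^\ell_y$, then $\iota_y\g=\iota_y$, so that $\g$ has trivial image. When all link groups are trivial, $[\g]\mapsto\g$ is a retraction onto $\aut(o)$ and $\iota$ is a natural transformation from this retraction to the identity.

In case (iii) every object of $\Cfrak/y$ has the form $(x,[f(\g)])$, and $[\g]$ is an isomorphism from this object to $(\g x,[1])$. A morphism $[\g]:x\to x'$ defines a morphism $(x,[1])\to(x',[1])$ precisely when $f(\g)\in\G'^\ell_y$.
\end{proof}

We shall use Quillen's Theorem A in the following form.

\begin{lemma}\label{lemma:A}
Let $\Cfrak_g\to\Dfrak_g\to\Efrak_g$ $(g\ge 0)$ be functors which commute with given functors $j$ that raise the index by one. Suppose that for every $g$ and every object $y$ of $\Efrak_g$ the map
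\[
\textstyle\varinjlim_n H_\pt(\Cfrak_{g+n}/j^ny)\to\varinjlim_n H_\pt(\Dfrak_{g+n}/j^ny)
\]
is an isomorphism. Then so is $\varinjlim_g H_\pt(\Cfrak_g)\to\varinjlim_g H_\pt(\Dfrak_g)$.
\end{lemma}
\begin{proof}
Let $\Cfrak\to\Dfrak\to\Efrak$ be the direct limit. Nerves, homology and the formation of $\Cfrak/y$ commute with direct limits, so that each $\Cfrak/y\to\Dfrak/y$ is a homology equivalence. The natural map $\hocolim_{y\in\Efrak}|B(\Cfrak/y)|\to|B\Cfrak|$ is a homotopy equivalence (see the proof of Thm.\ A in \cite{quillen}), and likewise for $\Dfrak$. The lemma follows, because homotopy colimits preserve homology equivalences.
\end{proof}

\section{Equations imposed by minimal vectors}

\subsection*{Perfect subsets}
For a lattice $L$ we denote by $S(L)\subset L\otimes L$ the group of symmetric tensors. It is generated by the squares $v^2=v\otimes v$, and a quadratic form $q$ on $L_\RR$ is the same thing as a linear form on $S(L)_\RR$. We put
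\[
\wt S(L):=S(L)\oplus\QQ
\]
and think of $(s,c)\in\wt S(L)$ as the affine function $q\mapsto q(s)+c$ on the space of quadratic forms. An example is $a_v:=(v^2,-1)$, which is the function $q\mapsto q(v)-1$.

The \emph{Ryshkov polyhedron} $\Rcal(L)$ is the convex set of positive definite forms $q$ with $q(v)\ge 1$ for all nonzero $v\in L$. For $q\in\Rcal(L)$ we have the finite set $\Pi(q):=\{v^2: v\in L,\ q(v)=1\}$. Following \cite{cl} we call such sets \emph{perfect}; this includes the empty set. The cones they span make up the perfect cone decomposition. An intersection of two perfect sets is perfect, for $\Pi(q)\cap\Pi(q')=\Pi(\frac12(q+q'))$.

Let $I_\Pi\subset L$ be the smallest primitive sublattice with $\Pi\subset S(I_\Pi)$. Whether $\Pi$ is perfect only depends on $(I_\Pi,\Pi)$, as we see by restricting forms and by taking orthogonal sums with forms of minimum $>1$. For a perfect set $\Pi$ we put
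\[
N_\Pi:=S(L)\cap\textstyle\sum_{v^2\in\Pi}\QQ v^2,\qquad
\wt N_\Pi:=\wt S(L)\cap\sum_{v^2\in\Pi}\QQ a_v .
\]
If $\Pi=\Pi(q)$, then $\wt N_\Pi=\{(s,-q(s)): s\in N_\Pi\}$. So the projection $\wt N_\Pi\to N_\Pi$ is an isomorphism. The members of $\wt N_\Pi$ are the equations for $q$ that are linear consequences of the list of its minimal vectors.

\subsection*{Forcing an equation}
By a \emph{system} we mean a lattice $L$ together with finitely many forms $q_1,\dots,q_m\in\Rcal(L)$, $m\ge1$. An \emph{extension} of this system is a system $(L';q'_1,\dots,q'_m)$ such that $L'$ contains $L$ as a primitive sublattice and $q'_i$ restricts to $q_i$. We call a vector $v\in L$ \emph{minimal} if $q_i(v)=1$ for all $i$, and we call two vectors \emph{orthogonal} if they are so for all $q_i$. An affine function is \emph{forced} if it is a $\QQ$-linear combination of the $a_v$ with $v$ minimal. It then remains forced in every extension.

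\begin{proposition}\label{prop:force}
Let $(L;q_1,\dots,q_m)$ be a system and let $W\subset\wt S(L)$ be a finite set of functions that vanish at every $q_i$. Then there is an extension in which all members of $W$ are forced.
\end{proposition}
\begin{proof}
Since extensions can be iterated, it suffices to treat one function at a time. We write $b_{u,v}$ for the function $q\mapsto q(u,v)$.

\emph{Step 1. If $u$ and $v$ are minimal and orthogonal, then $b_{u,v}$ is forced in an extension.}
On $L_\RR\oplus\RR y$ we define $q'_i(x+ty):=q_i(x)+\frac12t^2$, and we put
\[
z:=\tfrac12(u+v)+y,\qquad L':=L\oplus\ZZ z.
\]
Let us check that $q_i'\in\Rcal(L')$. Nonzero vectors of $L'$ with $t=0$ or $|t|\ge2$ have norm $\ge1$. The others are of the form $\pm(z-w)$ with $w\in L$. Since $q_i(u+v)=2$, the parallelogram law gives
\[
2q'_i(z-w)=2q_i\big(\tfrac12(u+v)-w\big)+1=q_i(w)+q_i(u+v-w).
\]
The right hand side is $\ge2$: either both vectors are nonzero, or one of them is $u+v$. The same formula shows that $z$, $z-u$, $z-v$ and $z-u-v$ are minimal. Hence $2b_{u,v}=a_z-a_{z-u}-a_{z-v}+a_{z-u-v}$ is forced.

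\emph{Step 2. For every nonzero $u\in L$ there is an extension $L'$, with an orthogonal decomposition $L'_\RR=L_\RR\oplus V$, in which $u$ is a sum of minimal vectors lying in $\RR u\oplus V$.}
Choose $n\ge4$ with $n^2\ge4q_i(u)$ for all $i$. Let $V$ be the real vector space spanned by $y_1,\dots,y_n$ subject to $\sum_k y_k=0$, with the positive definite form
\[
\textstyle q_V(\sum_kc_ky_k):=\frac1{n-1}\sum_{k<l}(c_k-c_l)^2 .
\]
So $q_V(y_k)=1$. We claim that $q_V(y)\ge\frac43$ for every integral combination $y=\sum c_ky_k$ other than $0$ and the $\pm y_k$. Indeed, if $\nu_t$ is the number of $k$ with $c_k>t$, then
\[
\textstyle\sum_{k<l}(c_k-c_l)^2\ge\sum_{k<l}|c_k-c_l|=\sum_{t\in\ZZ}\nu_t(n-\nu_t).
\]
The last sum has at least two nonzero terms or a term with $2\le\nu_t\le n-2$. So it is $\ge2(n-2)\ge\frac43(n-1)$.

Let $q'_i$ be the orthogonal sum of $q_i$ and $(1-q_i(u)/n^2)q_V$, and put
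\[
p_k:=u/n+y_k,\qquad L':=L+\ZZ p_1+\dots+\ZZ p_n .
\]
Then $q'_i(p_k)=1$ and $\sum_kp_k=u$. The last identity implies that $L'\cap L_\RR=L$. Let $x\in L'\ssm L$ have $V$-component $y$. If $y$ is not one of the $\pm y_k$, then $q'_i(x)\ge\frac34\cdot\frac43=1$. Otherwise $x=\pm(p_k+w)$ with $w\in L$. Since $u/n$ has $q_i$-length $\le\frac12$, it is a shortest vector of $u/n+L$, and so $q'_i(x)\ge q_i'(p_k)=1$.

\emph{Step 3. If $u,v\in L$ are orthogonal, then $b_{u,v}$ is forced in an extension.}
We may assume that $u$ and $v$ are nonzero. Apply Step 2 to $u$ and then, in the resulting system, to $v$. This yields $u=\sum_kp_k$ and $v=\sum_lp'_l$ with minimal vectors $p_k\in\RR u\oplus V$ and $p'_l\in\RR v\oplus V'$, where $L_\RR$, $V$ and $V'$ are mutually orthogonal. So $p_k$ and $p'_l$ are orthogonal. Repeated use of Step 1 forces every $b_{p_k,p'_l}$, and hence their sum $b_{u,v}$.

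\emph{Step 4. The general case.}
Let $h\in\wt S(L)$ vanish at every $q_i$. Adjoin a basis vector $e$ which is minimal and orthogonal to $L$. After adding a multiple of $a_e$ to $h$ and clearing denominators, we may assume that $h$ has no constant term. We can then write
\[
\textstyle h(q)=\sum_kq(u_k)-\sum_lq(v_l)
\]
with nonzero lattice vectors $u_k$ and $v_l$, repetitions being allowed. Adjoin new basis vectors $u'_k$ and $v'_l$, orthogonal to each other and to the lattice we already have, with $q_i(u'_k):=q_i(u_k)$ and $q_i(v'_l):=q_i(v_l)$. These numbers are $\ge1$, so that this is an extension. Put $u:=\sum_ku'_k$ and $v:=\sum_lv'_l$. Then $h$ is a linear combination of the functions
\[
q(u'_k)-q(u_k),\quad q(v'_l)-q(v_l),\quad q(u)-q(v),\quad q(u'_k,u'_{k'}),\quad q(v'_l,v'_{l'}),
\]
where $k\ne k'$ and $l\ne l'$. Each of these vanishes at every $q_i$. Since $q(x)-q(x')=q(x+x',x-x')$, each is of the form treated in Step 3.
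\end{proof}

\subsection*{A contractible category}
Let $\wt S(L)$ act trivially on the set of perfect subsets of $S(L)$, ordered by inclusion, and take the $\wt N_\Pi$ as link groups. We denote the category of this link system by $\Yfrak(L)$. A primitive embedding $L\subset L'$ induces a functor $\Yfrak(L)\to\Yfrak(L')$.

\begin{theorem}\label{thm:contractible}
The category $\Yfrak_\infty:=\varinjlim_r\Yfrak(\ZZ^r)$ is contractible.
\end{theorem}
\begin{proof}
Write $\wt S$ for the union of the $\wt S(\ZZ^r)$ and $\Pcal$ for the object set of $\Yfrak_\infty$. In this proof $L$ stands for $\ZZ^r$ with $r$ as large as needed. We always identify a primitive embedding $L\subset L'$ with a standard one $\ZZ^r\subset\ZZ^{r'}$.

The category $\Yfrak_\infty$ is the Grothendieck construction of the diagram of groups $\Pi\mapsto\wt S/\wt N_\Pi$. By Thomason's theorem \cite{thomason} it has the homotopy type of $\hocolim_\Pi B(\wt S/\wt N_\Pi)$. This is the realization of a simplicial space whose $n$th term is the classifying space of the partially ordered set
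\[
\Pcal_n:=\{(\Pi,x):\Pi\in\Pcal,\ x\in(\wt S/\wt N_\Pi)^n\},
\]
where $(\Pi,x)\le(\Pi',x')$ means that $\Pi\subset\Pi'$ and that $x$ maps to $x'$. So it is enough to prove that every $\Pcal_n$ is contractible.

We regard $f\in\wt S^n$ as an $\RR^n$-valued affine function and let $\Pcal_f\subset\Pcal_n$ consist of the $(\Pi,x)$ for which $f$ represents $x$. A chain in $\Pcal_n$ lies in $\Pcal_f$ as soon as its least element does. So the subcomplexes $|B\Pcal_f|$ cover $|B\Pcal_n|$. The intersection $\Pcal_{f_0}\cap\dots\cap\Pcal_{f_k}$ is isomorphic to
\[
\Pcal(W):=\{\Pi\in\Pcal: W\subset\wt N_\Pi\},
\]
where $W\subset\wt S(L)$ is the finite set of components of the differences $f_j-f_0$.

\emph{Claim: $\Pcal(W)$ is contractible if $W$ has a common zero in $\Rcal(L)$, and is empty otherwise.}
If $\Pi(q)\in\Pcal(W)$, then $W$ vanishes at $q$. Conversely, if $W$ has a common zero, then $\Pcal(W)$ is nonempty by Proposition \ref{prop:force} with $m=1$. Now let $\Pi_1,\dots,\Pi_m\in\Pcal(W)$. After enlarging $L$ we can write $\Pi_i=\Pi(q_i)$ with $q_i\in\Rcal(L)$. Proposition \ref{prop:force} provides an extension $(L';q'_1,\dots,q'_m)$ such that the perfect set $\Pi_*:=\bigcap_i\Pi(q'_i)$ belongs to $\Pcal(W)$. Since $\Pi_i\cup\Pi_*\subset\Pi(q'_i)$, there is a smallest perfect set $\Pi_i\vee\Pi_*$ containing $\Pi_i\cup\Pi_*$. It belongs to $\Pcal(W)$ and depends on $\Pi_i$ in an order preserving way. The inclusions
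\[
\Pi_i\subset\Pi_i\vee\Pi_*\supset\Pi_*
\]
show that the embedding of $\{\Pi_1,\dots,\Pi_m\}$ in $\Pcal(W)$ is null homotopic. As this holds for every finite subset, the claim follows.

By the nerve theorem \cite[Thm.\ 10.6]{bjorner}, $\Pcal_n$ has the homotopy type of the nerve $\Delta$ of our covering. By the claim, a finite subset of $\wt S(L)^n$ is a simplex of $\Delta$ if and only if its members take the same value at some point of $\Rcal(L)$.

Let $\Delta'\subset\Delta$ be a finite subcomplex, with vertices in $\wt S(L)^n$. For each simplex $\beta$ of $\Delta'$ choose $q_\beta\in\Rcal(L)$ at which its vertices have a common value $(y_{\beta,1},\dots,y_{\beta,n})$. Choose an integer $c$ with $y_{\beta,k}+c\ge1$ for all $\beta$ and $k$. Let $L':=L\oplus\ZZ e_1\oplus\dots\oplus\ZZ e_n$ and define $f_*\in\wt S(L')^n$ by
\[
f_*(q):=(q(e_1)-c,\dots,q(e_n)-c).
\]
The orthogonal sum of $q_\beta$ and the diagonal form with entries $y_{\beta,k}+c$ lies in $\Rcal(L')$, and at this point $f_*$ agrees with the vertices of $\beta$. So $\Delta$ contains the cone over $\Delta'$ with apex $f_*$. Hence $\Delta$ is contractible.
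\end{proof}

\section{The stable homotopy type of the perfect cone compactification}

\subsection*{The categories}
Let $H^g$ be the standard unimodular symplectic lattice, with symplectic basis $e_1,f_1,\dots,e_g,f_g$. We put $\G_g:=\Sp(H^g)$ and $\Sp(\ZZ):=\bigcup_g\G_g$. For a primitive isotropic sublattice $I\subset H^g$ we identify $S(I)$ with the group of $\g\in\G_g$ that act trivially on $I^\perp$, by letting $v^2$ correspond to the transvection $x\mapsto x+\la x,v\ra v$. This is a normal subgroup of the group $P^\ell_I$ of $\g\in\G_g$ that preserve $I$ and act trivially on $I^\perp/I$. We need five link systems.
\smallskip
\begin{center}
\begin{tabular}{c l l c}
category & group & partially ordered set & link group\\ \hline
$\Tfrak_g$ & $\G_g$ & perfect $\Pi\subset S(H^g)$ with $I_\Pi$ isotropic & $N_\Pi$\\
$\wt\Tfrak_g$ & $\G_g\times\QQ$ & the same, with $\QQ$ acting trivially & $\wt N_\Pi$\\
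$\Sfrak_g$ & $\G_g$ & primitive isotropic $I\subset H^g$ & $\{1\}$\\
$\Ufrak_g$ & $\G_g$ & the same & $S(I)$\\
$\Wfrak_g$ & $\G_g$ & the same & $P^\ell_I$
\end{tabular}
\end{center}
\smallskip
Here $\Sfrak_g$ and $\Wfrak_g$ are the Satake category and the Charney-Lee category of \cite{cl}. We have evident functors
\[
\G_g\subset\wt\Tfrak_g\to\Tfrak_g\to\Ufrak_g\qquad\text{and}\qquad\G_g\subset\Sfrak_g\to\Ufrak_g\to\Wfrak_g,
\]
where $\G_g$ acts as a group of automorphisms of the least object and $\Tfrak_g\to\Ufrak_g$ is given by $\Pi\mapsto I_\Pi$. The two resulting functors $\G_g\to\Ufrak_g$ coincide.

For each of these categories the inclusion $H^g\subset H^{g+1}$ induces a functor $i$ that raises $g$ by one. We indicate the direct limit with respect to $i$ by the subscript $\infty$. There is a second such functor $j$. It agrees with $i$ on the groups, but on objects it is given by
\[
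j(\Pi):=\Pi\cup\{e_{g+1}^2\},\qquad j(I):=I\oplus\ZZ e_{g+1}.
\]
The functors displayed above commute with $i$ and with $j$. The morphisms $[1]:i(x)\to j(x)$ form a natural transformation, and so $i$ and $j$ induce the same map on homology. Geometrically, passing from $i$ to $j$ amounts to moving the elliptic curve $E$ to the cusp.

The theorem of Chen and Looijenga \cite[\S 5]{cl} that we take as our starting point says that $\G_g\subset\Tfrak_g$ represents the stacky homotopy type of $\Acal_g\subset\Acal_g^\perf$, with $i$ representing $i_E$. In particular there are isomorphisms $H^\pt(\Acal_g^\perf;\QQ)\cong H^\pt(\Tfrak_g;\QQ)$ under which $i_E^*$ corresponds to $i^*$. Accordingly, by the stacky homotopy type of $\Acal_\infty^\perf$ we mean the homotopy type of $|B\Tfrak_\infty|$.

\subsection*{The main theorem}
The group $\Sp(\ZZ)$ is perfect. Its plus construction $B\!\Sp(\ZZ)\to B\!\Sp(\ZZ)^+$ is characterized as a homology equivalence with simply connected target, and $\KSp_k(\ZZ):=\pi_kB\!\Sp(\ZZ)^+$ for $k\ge1$.

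\begin{theorem}\label{thm:main}
The stacky homotopy type of $\Acal_\infty^\perf$ is given by a homotopy equivalence
\[
|B\Tfrak_\infty|\simeq B\!\Sp(\ZZ)^+\times K(\QQ,2).
\]
Its restriction to $B\!\Sp(\ZZ)$, the stacky homotopy type of $\Acal_\infty$, has the plus construction as its first component and is null homotopic in the second.
\end{theorem}

The proof rests on two lemmas.

\begin{lemma}\label{lemma:TU}
The functor $\wt\Tfrak_\infty\to\Ufrak_\infty$ is a homology equivalence.
\end{lemma}
\begin{proof}
We may form the direct limits of the homology groups with $j$ instead of $i$. We apply Lemma \ref{lemma:A} to $\wt\Tfrak_g\to\Ufrak_g=\Ufrak_g$. The category $\Ufrak_g/I$ has a final object and so is contractible. The preimage of $S(I)$ in $\G_g\times\QQ$ is $\wt S(I)$. So Lemma \ref{lemma:link}(iii) gives an equivalence $\Yfrak(I)\subset\wt\Tfrak_g/I$, and this is compatible with $j$. The functor $j:\Yfrak(I)\to\Yfrak(I\oplus\ZZ e_{g+1})$ is homotopic to the one induced by the inclusion of lattices, again via the morphisms $[1]$. Hence $\varinjlim_nH_\pt(\wt\Tfrak_{g+n}/j^nI)\cong H_\pt(\Yfrak_\infty)$. By Theorem \ref{thm:contractible} this is the homology of a point.
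\end{proof}

The second lemma is in the spirit of the work of Giffen and Charney-Lee on Hermitian $K$-theory \cite{charneylee:giffen}. We derive it from Betley's theorem (\cite[Thm.\ 4.2]{betley}, see also \cite[Thm.\ F.3]{dv}): \emph{if $F$ is a functor from lattices to abelian groups which has finite degree in the sense of Eilenberg-MacLane and satisfies $F(0)=0$, then $\varinjlim_rH_\pt(\GL_r(\ZZ);F(\ZZ^r))=0$.}

\begin{lemma}\label{lemma:GU}
The inclusion $\Sp(\ZZ)\subset\Ufrak_\infty$ is a homology equivalence.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:link}(ii) we may replace $\G_g$ by $\Sfrak_g$. We again use $j$, and apply Lemma \ref{lemma:A} to $\Sfrak_g\to\Ufrak_g\to\Wfrak_g$. Parts (iii) and (i) of Lemma \ref{lemma:link} identify $\Sfrak_g/I\to\Ufrak_g/I$ up to homotopy with $P^\ell_I\to P^\ell_I/S(I)$, compatibly with $j$. Note that $j$ raises the rank of $I$ and does not change the symplectic lattice $M:=I^\perp/I$.

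A splitting $H^g=I\oplus M\oplus I^\vee$ identifies our homomorphism with
\begin{equation}\label{eqn:heis}
\GL(I)\ltimes\heis(I)\to\GL(I)\ltimes(I\otimes M).
\end{equation}
The unipotent group $\heis(I)$ can be described as follows. The symplectic form of $M$ defines a pairing $\la\ ,\ \ra$ on $I\otimes M$ with values in $I\otimes I$. Then $\heis(I)$ consists of the $(x,b)\in(I\otimes M)\times(I\otimes I)$ with $b-b^t=\la x,x\ra$, and the product is $(x,b)(x',b')=(x+x',b+b'+\la x,x'\ra)$. So for fixed $M$ we have a central extension
\[
0\to S(I)\to\heis(I)\to I\otimes M\to0
\]
which is functorial for arbitrary homomorphisms of lattices $I$. Its Hochschild-Serre spectral sequence has $E^2_{a,b}=\wedge^a(I\otimes M)\otimes\wedge^bS(I)$, a functor of degree $\le a+2b$. Functors of finite degree are closed under subquotients and extensions. So $I\mapsto H_k(\heis(I))$ has finite degree, and for $k>0$ it vanishes on the zero lattice. The same is true of $I\mapsto H_k(I\otimes M)$.

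Betley's theorem and the spectral sequences of the two semidirect products now show that, in the limit for $\rk I\to\infty$, both sides of \eqref{eqn:heis} map to $\GL(I)$ by a homology equivalence. Hence \eqref{eqn:heis} becomes a homology equivalence as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Sp(\ZZ)$ is generated by the transvections $v^2$ with $v$ primitive. These lie in link groups of $\Ufrak_\infty$, which is therefore simply connected by Lemma \ref{lemma:link}(ii). So Lemma \ref{lemma:GU} tells us that $B\!\Sp(\ZZ)\to|B\Ufrak_\infty|$ is the plus construction.

Similarly, $\pi_1(\wt\Tfrak_\infty)$ is a quotient of $\Sp(\ZZ)\times\QQ$ in which every $a_v=(v^2,-1)$ with $v$ primitive becomes trivial. It is thus a quotient of $\QQ$, and in particular abelian. But $H_1(\wt\Tfrak_\infty)=0$ by Lemma \ref{lemma:TU}, and so $\wt\Tfrak_\infty$ is simply connected. By the same lemma and Whitehead's theorem, $\wt\Tfrak_\infty\to\Ufrak_\infty$ is a homotopy equivalence.

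Since $\wt N_\Pi\to N_\Pi$ is bijective, the central subgroup $\QQ$ acts freely on each morphism set of $\wt\Tfrak_\infty$, with quotient the corresponding morphism set of $\Tfrak_\infty$. So the simplicial abelian group $B\QQ$ acts freely on $B\wt\Tfrak_\infty$ with quotient $B\Tfrak_\infty$. This principal bundle gives a fibration sequence
\[
|B\wt\Tfrak_\infty|\to|B\Tfrak_\infty|\xrightarrow{\ \delta\ }K(\QQ,2).
\]
We have just seen that $|B\Tfrak_\infty|\to|B\Ufrak_\infty|$ restricts to a homotopy equivalence on the fiber. Hence $|B\Tfrak_\infty|\to|B\Ufrak_\infty|\times K(\QQ,2)$ is a homotopy equivalence. Finally, $\delta$ is null homotopic on $B\!\Sp(\ZZ)$, because $\Sp(\ZZ)\subset\Tfrak_\infty$ lifts to $\wt\Tfrak_\infty$.
\end{proof}

The Hodge bundle extends to $\Acal_g^\perf$, and its Chern classes $\lambda_k$ are compatible with $i_E^*$. So is the class of $D$, which is the $\QQ$-Cartier divisor defined by the conewise linear function with value $1$ on all squares of primitive vectors.

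\begin{corollary}\label{cor:main}
The stacky homotopy type of $\Acal_\infty^\perf$ has the following properties.
\begin{enumerate}
\item[(i)] It is simply connected, with $\pi_2\cong\ZZ\oplus\QQ$ and $\pi_k\cong\KSp_k(\ZZ)$ for $k\ge3$.
\item[(ii)] The inclusion $\Acal_\infty\subset\Acal_\infty^\perf$ induces an isomorphism on homology with coefficients in any finite abelian group.
\item[(iii)] Its rational cohomology $\varprojlim_gH^\pt(\Acal_g^\perf;\QQ)$ is the polynomial algebra on $D,\lambda_1,\lambda_3,\lambda_5,\dots$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $\KSp_2(\ZZ)=H_2(\Sp(\ZZ))\cong\ZZ$, and $K(\QQ,2)$ is acyclic for finite coefficients. This gives (i) and (ii). By the theorem, the rational cohomology is $H^\pt(\Sp(\ZZ);\QQ)\otimes\QQ[\delta]$, and restriction to $\Acal_\infty$ is reduction modulo $\delta$. The class of $D$ vanishes on $\Acal_\infty$ and is nonzero (already for $g=1$). So it is a nonzero multiple of $\delta$, and (iii) follows from Borel's theorem.
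\end{proof}

\begin{remark}
One might have expected $\PP^\infty=K(\ZZ,2)$ as the second factor. We get $\QQ$ because no fixed multiple of $D$ is Cartier for all $g$. Indeed, Proposition \ref{prop:force}, applied to the form $(1+\frac1n)x^2$ on $\ZZ$, yields an element of some $N_\Pi$ on which the function defining $D$ takes the value $1+\frac1n$.
\end{remark}

\begin{remark}
The category that \cite{cl} attaches to an arbitrary toroidal compactification $\Acal_g^\Sigma$ also has a functor to $\Ufrak_g$. Since $|B\Ufrak_\infty|\simeq B\!\Sp(\ZZ)^+$, the natural map from the stacky homotopy type of $\Acal_g$ to $B\!\Sp(\ZZ)^+$ extends to that of $\Acal_g^\Sigma$. In particular, every stable integral cohomology class of $\Acal_g$ has a preferred extension over every toroidal boundary.
\end{remark}

\section{The intersection cohomology and the pure cohomology}

\subsection*{The strata}
From now on coefficients are rational, and $\Lambda:=\QQ[\lambda_1,\lambda_3,\dots]$. By the \emph{type} of a perfect set $\Pi$ we mean the isomorphism class of the pair $(I_\Pi,\Pi)$. We write $\aut(\Pi)$ for the finite automorphism group of this pair, and put $r=r(\Pi):=\rk I_\Pi$ and $d=d(\Pi):=\rk N_\Pi$. Then $d\ge r$, and by a theorem of Voronoi there are only finitely many types with given $r$.

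We recall the description of the strata from \cite{ght}. They are indexed by the types with $r\le g$. The stratum of type $\Pi$ has codimension $d$. It is the quotient by $\aut(\Pi)$ of a torus bundle $Z_g(\Pi)$ over the $r$-fold fiber power of the universal abelian variety over $\Acal_{g-r}$. Along this stratum, $\Acal_g^\perf$ is modeled on the $\aut(\Pi)$-quotient of a bundle over $Z_g(\Pi)$ whose structure group is a torus. The fiber $V_\Pi$ of that bundle is the $d$-dimensional affine toric variety defined by the lattice $N_\Pi$ and the cone spanned by $\Pi$. The map $i_E$ is transversal to the strata and identifies these fibers \cite{ght2}.

Grushevsky, Hulek and Tommasi \cite[\S\S 6 and 8]{ght} computed that
\begin{equation}\label{eqn:strata}
H^\pt(Z_g(\Pi))\cong\Lambda\otimes\sym(N_{\Pi,\QQ}^\vee)\quad\text{in degrees }<g-r-1,
\end{equation}
with $N_{\Pi,\QQ}^\vee$ placed in degree $2$. For $r=0$ this holds in degrees $<g$. Indeed, Borel's theorem with coefficients and invariant theory give $\Lambda\otimes\sym(S(I_\Pi)_\QQ^\vee)$ for the fiber power in degrees $<g-r$, and the Chern classes of the torus bundle form a basis of the annihilator of $N_\Pi$ in $S(I_\Pi)_\QQ^\vee$. So \eqref{eqn:strata} is $\aut(\Pi)$-equivariant and compatible with $i_E^*$.

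We also need the fact that for $d>0$ the intersection cohomology of $V_\Pi$ is concentrated in even degrees $<d$. More precisely, project the boundary of the cone along an interior rational ray. This gives the fan of a polarized projective toric variety of dimension $d-1$, and $\IH^\pt(V_\Pi)$ is the cokernel of the Lefschetz operator on its intersection cohomology \cite{fieseler}. By duality, $\IH^j_c(V_\Pi)$ can only be nonzero when $j$ is even and $d<j\le2d$.

\begin{theorem}\label{thm:ih}
Let $X\subset\Acal_g^\perf$ be an open union of strata. In degrees $\le g-2$ we have an isomorphism of graded vector spaces
\[
\IH^\pt(X)\cong\Lambda\otimes\bigoplus_\Pi\big(\IH^\pt_c(V_\Pi)\otimes\sym(N_{\Pi,\QQ}^\vee)\big)^{\aut(\Pi)},
\]
where the sum is over the types that occur in $X$. In particular, for $g\ge k+2$ the space $\IH^k(\Acal_g^\perf)$ is independent of $g$, and it is zero if $k$ is odd.
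\end{theorem}
\begin{proof}
We adapt the parity argument that \cite{ght} uses for homology. Filtering $X$ by the codimension of the strata gives a spectral sequence converging to $\IH^\pt(X)$. Its first page is the sum of the intersection cohomology groups with supports in the individual strata. Along the stratum of type $\Pi$ the local cohomology sheaves of the intersection complex are local systems with fiber $\IH^j_{\{0\}}(V_\Pi)=\IH^j_c(V_\Pi)$. They become constant on $Z_g(\Pi)$, since a torus is connected. So the contribution of this stratum is the abutment of a spectral sequence with terms
\begin{equation}\label{eqn:terms}
\big(H^l(Z_g(\Pi))\otimes\IH^j_c(V_\Pi)\big)^{\aut(\Pi)}
\end{equation}
in total degree $l+j$.

Suppose that $l+j<g$ and that \eqref{eqn:terms} is nonzero. If $\Pi\ne\emptyset$, then $j\ge d+1\ge r+1$, so that $l<g-r-1$. Hence \eqref{eqn:strata} applies, as it does for $\Pi=\emptyset$. So in total degree $<g$ the terms are those listed in the theorem, and they vanish in odd degree. The terms of total degree $\le g-2$ therefore survive both spectral sequences. A nonempty type can only contribute in degree $k$ if $r\le d<k$, and all such types occur in $\Acal_g^\perf$.
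\end{proof}

The terms with $j=2d$ add up to the stable homology $H_{g(g+1)-\pt}(\Acal_g^\perf)$ found in \cite{ght}, \cite{ght2}. Question 1.3 of \cite{ght} asks whether the surjection $\IH^k(\Acal_g^\perf)\to H_{g(g+1)-k}(\Acal_g^\perf)$ is an isomorphism for $k<g$. The next example shows that it is not.

\begin{example}[The root lattice $D_4$]
Let $\Pi$ consist of the twelve squares of the roots of $D_4$, so that $d=10$. Up to sign, the roots fall into three orthogonal frames. The three corresponding sums of squares are equal, and this accounts for all linear relations in $\Pi$. Projection along this common sum yields, up to a change of lattice, the fan of $(\PP^3)^3$. Hence
\[
\IH^\pt(V_\Pi)\cong\QQ[x_1,x_2,x_3]/(x_1^4,\,x_2^4,\,x_3^4,\,x_1+x_2+x_3),
\]
with $\aut(\Pi)$ permuting the degree $2$ generators $x_i$. The class $x_1x_2x_3$ is a nonzero invariant of degree $6$, so that $\IH^{14}_c(V_\Pi)$ has a nonzero invariant as well. We may multiply the latter by any power of the invariant linear form on $N_\Pi$ which is $1$ on $\Pi$. We conclude that
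\[
\dim\IH^k(\Acal_g^\perf)>\dim H_{g(g+1)-k}(\Acal_g^\perf)\quad\text{for $k\ge14$ even and $g\ge k+2$.}
\]
\end{example}

\subsection*{The pure cohomology}
Since $\Acal_g^\perf$ is projective, $H^k(\Acal_g^\perf)$ has weights $\le k$, and $W_{k-1}H^k$ is the kernel of the natural map $H^k\to\IH^k$ \cite{weber}. On the quotient $\gr^W_kH^k$ the limit of Corollary \ref{cor:main} is attained at a finite stage.

\begin{theorem}\label{thm:pure}
For every $k$ and all sufficiently large $g$, the degree $k$ part of $\QQ[D,\lambda_1,\lambda_3,\dots]$ maps isomorphically onto $\gr^W_kH^k(\Acal_g^\perf)$.
\end{theorem}
\begin{proof}
Denote this degree $k$ part by $A^k$. It has finite dimension, and so by Corollary \ref{cor:main} it embeds in $H^k(\Acal_g^\perf)$ for large $g$. On a finite projective cover its elements are polynomials in Chern classes of algebraic vector bundles. Its image is therefore pure of weight $k$ and meets $W_{k-1}$ trivially. This proves injectivity.

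Let $X_g\subset\Acal_g^\perf$ be the union of the strata of codimension $\le k$. The other strata contribute to \eqref{eqn:terms} only in total degree $>k$, and so $\IH^k(\Acal_g^\perf)\to\IH^k(X_g)$ is injective. Hence a class in $H^k(\Acal_g^\perf)$ which vanishes on $X_g$ lies in $W_{k-1}$.

For $g\ge k$ the strata of $X_g$ are indexed by a fixed finite set of types. The spectral sequences of the preceding proof also exist for the constant sheaf, with $H^j_c(V_\Pi)$ in place of $\IH_c^j(V_\Pi)$. By transversality and \eqref{eqn:strata}, $i_E$ induces an isomorphism on their terms in a range of degrees that tends to infinity with $g$. So there is a $g_0$ such that $H^k(X_g)\to H^k(X_{g_0})$ is bijective for all $g\ge g_0$.

The spaces $H^k(\Acal_g^\perf)$ have finite dimension. So for large $g$ the image of $H^k(\Acal_g^\perf)$ in $H^k(\Acal_{g_0}^\perf)$ equals that of the inverse limit, which is $A^k$. For such $g$, every class in $H^k(\Acal_g^\perf)$ differs from an element of $A^k$ by a class that vanishes on $\Acal_{g_0}^\perf$. This difference vanishes on $X_{g_0}$, hence on $X_g$, and so lies in $W_{k-1}$.
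\end{proof}

\section{The growth of the Betti numbers}
The classes of lower weight behave quite differently. It is well known that a toric variety with non-simplicial cones can have odd cohomology which reflects the linear relations among the rays (see for instance \cite{mcconnell}). We show that this happens on a large scale for $\Acal_g^\perf$.

\begin{theorem}\label{thm:betti}
For every odd $k\ge3$ and every $\varepsilon>0$ we have
\[
\dim H^k(\Acal_g^\perf)\ge g^{(1/8-\varepsilon)g^2}
\]
for all sufficiently large $g$. In particular, the rational cohomology of $\Acal_g^\perf$ does not stabilize.
\end{theorem}

Let us call a perfect set $\Pi$ with $r(\Pi)=g$ a \emph{circuit of genus $g$} if
\begin{enumerate}
\item[(a)] $\Pi$ spans $S(I_\Pi)_\QQ$ and has $\frac12g(g+1)+1$ elements, so that its space $R$ of linear relations has dimension one,
\item[(b)] a nonzero relation involves every element of $\Pi$, and has at least $g$ positive and at least $g$ negative coefficients,
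\item[(c)] $\aut(\Pi)$ acts trivially on $R$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Let $\Pi$ be a circuit of genus $g\ge k$, and write $\Pi=\Pi_+\sqcup\Pi_-$ according to the signs in its relation. The proper faces of the cone spanned by $\Pi$ are spanned by the subsets that contain neither $\Pi_+$ nor $\Pi_-$, and so they are simplicial. By Cox's construction \cite{cox}, $V_\Pi\ssm\{0\}$ is the quotient of
\[
(\CC^{\Pi_+}\ssm\{0\})\times(\CC^{\Pi_-}\ssm\{0\})
\]
by a diagonalizable group which acts with finite stabilizers and has $R$ as its space of rational cocharacters. This product is $(2g-2)$-connected. So in degrees $\le2g-2$ the cohomology of $V_\Pi\ssm\{0\}$ is $\aut(\Pi)$-equivariantly isomorphic to $\sym(R^\vee)$, with $R^\vee$ in degree $2$.

The stratum of type $\Pi$ is a point $x$, at which $\Acal_g^\perf$ is locally isomorphic to $V_\Pi/\aut(\Pi)$. As $k-1$ is even and positive, property (c) gives
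\[
H^k_{\{x\}}(\Acal_g^\perf)\cong H^{k-1}(V_\Pi\ssm\{0\})^{\aut(\Pi)}\cong\QQ .
\]

Let $C$ be the finite set of all such points and let $X^\circ$ be the union of the strata with simplicial cones. Then $X^\circ$ and $X^\circ\cup C$ are open in $\Acal_g^\perf$, and we have an exact sequence
\[
H^{k-1}(X^\circ)\to H^k_C(\Acal_g^\perf)\to H^k(X^\circ\cup C).
\]
The second map factors through $H^k(\Acal_g^\perf)$. Hence
\[
\dim H^k(\Acal_g^\perf)\ge\#C-\dim H^{k-1}(X^\circ).
\]
Since $X^\circ$ is a rational homology manifold, its cohomology is its intersection cohomology. So by Theorem \ref{thm:ih} the last term is bounded independently of $g$. The theorem now follows from Lemma \ref{lemma:circuits} below.
\end{proof}

Large families of perfect lattices were constructed by Bacher \cite{bacher}, but we need exact control of the relations among the minimal vectors. We obtain it by gluing one minimal vector to the root lattice $A_g$, and then passing to overlattices by an averaging argument of Minkowski-Hlawka type.

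\begin{lemma}\label{lemma:circuits}
There are at least $g^{(1/8-o(1))g^2}$ types of circuits of genus $g$.
\end{lemma}
\begin{proof}
Let $g$ be large and put $n:=g+1$. Let $A\subset\ZZ^n$ be the lattice of vectors with coordinate sum zero. Its shortest nonzero vectors are the roots $\epsilon_s-\epsilon_t$, which have $|\epsilon_s-\epsilon_t|^2=2$, and their squares form a basis of $S(A)_\QQ$.

Let $m$ be the least positive integer with $2m^2\ge n+14$. Every integer $\ge14$ is a nonnegative integral combination of $3$ and $8$, so that we can write $2m^2-n=3n_2+8n_3$ with $0\le n_2,n_3=O(\sqrt n)$. Put $n_1:=n-n_2-n_3$. Then $n_1+4n_2+9n_3=2m^2$, which shows that $n_1$ has the parity of $2n_2+3n_3$. So $A$ contains a vector $a$ with $n_1$ coordinates $\pm1$, $n_2$ coordinates $2$ and $n_3$ coordinates $3$. We put
\[
w:=a/m,\qquad L_0:=A+\ZZ w .
\]
Then $|w|^2=2$. For nonzero $\alpha\in A$ we have $|w\cdot\alpha|\le\frac3m\sum_s|\alpha_s|\le\frac3m|\alpha|^2$, and so $|w+\alpha|^2>2$. If $l\not\equiv0,\pm1\pmod m$, then every vector in $lw+A$ has $n_1$ coordinates of absolute value $\ge2/m$, and so has squared length $\ge4n_1/m^2>2$. Hence the nonzero $x\in L_0$ with $|x|^2\le2$ are the roots and $\pm w$.

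Let $\Pi$ be the set of their squares. Since $\sum_sw_s=0$, we have
\[
w^2+\sum_{s<t}w_sw_t\,(\epsilon_s-\epsilon_t)^2=0 .
\]
No coordinate of $w$ is zero and both signs occur, so that (a) and (b) hold. The coefficient of $w^2$ is the only one of largest absolute value. So every linear automorphism of $A_\RR$ that preserves $\Pi$ fixes $w^2$, fixes the relation, and permutes the roots. This gives (c).

Call a lattice $L$ with $L_0\subset L\subset A_\QQ$ \emph{good} if $L\ssm L_0$ contains no $x$ with $|x|^2\le2$. Then $\Pi$ is the perfect set of the form $\frac12|x|^2$ on $L$, and $(L,\Pi)$ is a circuit of genus $g$. By the preceding paragraph, two good lattices give the same type only if they differ by one of the $2\cdot n!$ automorphisms of the root system. It remains to find many good lattices.

Choose a prime $p$ with $\sqrt g/20\le p\le\sqrt g/10$, and consider the lattices $L$ for which $L/L_0$ is a subspace of dimension $h:=\lfloor g/2\rfloor$ of $p^{-1}L_0/L_0\cong\FF_p^g$. Their number is at least
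\[
p^{h(g-h)}=g^{(1/8-o(1))g^2}.
\]
A given $x\in p^{-1}L_0\ssm L_0$ lies in a fraction $(p^h-1)/(p^g-1)\le p^{-g/2}$ of them. If $|x|^2\le2$, then $px$ is a vector of $L_0$ of squared length $\le2p^2$. Two such vectors in the same coset of $A$ differ by an integral vector of squared length $\le8p^2$, that is, by a sum of at most $8p^2$ vectors $\pm\epsilon_s$. As there are $m$ cosets, the number of such $x$ is at most $m(2n+1)^{8p^2}$. So the fraction of our lattices that are not good is at most
\[
m(2n+1)^{8p^2}p^{-g/2}\le g^{(8/100-1/4+o(1))g},
\]
which tends to zero. Since $2\cdot n!=g^{O(g)}$, the lemma follows.
\end{proof}

\begin{remark}
By Corollary \ref{cor:main}, every rational homology class of odd degree on $\Acal_g^\perf$ dies in $\Acal_{g'}^\perf$ for some $g'>g$. So the classes of Theorem \ref{thm:betti} are all transient: they are created in each genus faster than stabilization removes them.
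\end{remark}

\end{document}
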